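\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\R{\mathbb R}\def\C{\mathbb C}
\def\CP{\mathbb{CP}}\def\bC{\mathbf C}\def\cE{\mathcal E}\def\cO{\mathcal O}

\title[Exact fillings of ADC and flexibly fillable manifolds]{Exact fillings of asymptotically dynamically convex and flexibly fillable manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Zhou's invariance theorem for fillings of an asymptotically dynamically convex contact manifold applies to exact fillings with vanishing first Chern class. We show that this condition holds automatically once one topologically simple filling has vanishing symplectic cohomology. We then go beyond asymptotically dynamically convex manifolds. For an arbitrary flexible Weinstein domain of dimension at least six, every exact filling of its boundary has vanishing symplectic cohomology and the integral cohomology of the flexible filling. Here nothing is assumed about the first Chern class or the fundamental group of either filling.
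\end{abstract}
\maketitle

\section{Introduction}
How much of a symplectic filling is determined by its contact boundary? Gromov \cite{Gr} showed that the standard $3$-sphere has a unique exact filling. By the Eliashberg--Floer--McDuff theorem \cite{Mc}, exact fillings of higher dimensional standard spheres are diffeomorphic to balls. Barth--Geiges--Zehmisch \cite{BGZ} extended smooth uniqueness to simply connected subcritically fillable manifolds. These results concern all exact fillings.

Beyond the subcritical case, much of what is known rests on an index condition. If $(Y^{2n-1},\xi)$ has $c_1(\xi)=0$, a contractible non-degenerate Reeb orbit has a degree $\deg\gamma=\mu_{CZ}(\gamma)+n-3$. Following Lazarev \cite{La}, $Y$ is \emph{asymptotically dynamically convex} (ADC) if there are contact forms $\alpha_1>\alpha_2>\cdots$ and numbers $D_i\to\infty$ such that the contractible orbits of $\alpha_i$ of period less than $D_i$ are non-degenerate of positive degree. It is \emph{strongly ADC} if in addition all orbits of period less than $D_i$ are contractible, for instance if $\pi_1(Y)=0$. An exact filling $W$ is \emph{topologically simple} if $c_1(W)=0$ and, unless $Y$ is strongly ADC, $\pi_1(Y)\to\pi_1(W)$ is injective. Zhou \cite[Theorem A, Corollary B]{Z1} proved that the map $\delta_\partial:SH^*_+(W)\to H^{*+1}(Y)$ is the same for all topologically simple exact fillings of an ADC manifold. It follows that if one of them has vanishing symplectic cohomology, then all do, and all have the same cohomology.

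The hypothesis $c_1(W)=0$ concerns the filling that one is trying to determine. It has since been removed for $Y=\partial(V\times\mathbb D)$ \cite{Z3}. It has also been partly removed when $Y$ bounds a flexible domain $W_0$ with torsion first Chern class \cite[Theorem 1.4]{Z4}. There, all exact fillings are shown to have vanishing symplectic cohomology if $n$ is even. They are shown to have the cohomology of $W_0$ if the intersection form of $W_0$ is zero, or if it has rank one, $n$ is even and $b_1(W_0)=0$. In this paper we remove all of these restrictions.

\subsection{Fillings of ADC manifolds}
Coefficients are $\Z$ unless specified. An isomorphism \emph{over $H^*(Y)$} is a graded group isomorphism that commutes with the restrictions to $Y$.

\begin{thmx}\label{A}
Let $Y$ be an ADC manifold with a topologically simple exact filling $W_0$ such that $SH^*(W_0)=0$. Let $W$ be any exact filling of $Y$; if $Y$ is not strongly ADC, assume that $\pi_1(Y)\to\pi_1(W)$ is injective. Then $c_1(W)=0$, $SH^*(W)=0$, and $H^*(W)\cong H^*(W_0)$ over $H^*(Y)$.
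\end{thmx}

The conclusion on $c_1$ needs much less than vanishing. The following hypothesis is stated in terms of the Gutt--Hutchings capacities \cite{GH}, and is spelled out in \S\ref{s5}.

\begin{thmx}\label{B}
In Theorem \ref{A}, replace $SH^*(W_0)=0$ by the assumption that $c^{GH}_{3n+1}(W_0)<\infty$. Then $c_1(W)$ is torsion, and the maps $\delta_\partial$ of $W$ and $W_0$ are isomorphic.
\end{thmx}

All these capacities are finite when $W_0$ has a higher dilation in the sense of Zhao \cite{Zhao}. So Theorem \ref{B} applies, for example, to every exact filling of $ST^*Q$, where $Q$ is closed, simply connected, spin and of dimension at least $4$.

\subsection{Flexibly fillable manifolds}
The boundary of a flexible domain is ADC only when its first Chern class vanishes. Our main result has no such condition.

\begin{thmx}\label{C}
Let $W_0$ be a flexible Weinstein domain of dimension $2n\ge6$, and let $W$ be any exact filling of $Y=\partial W_0$. Then $SH^*(W)=0$ and $H^*(W)\cong H^*(W_0)$ over $H^*(Y)$.
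\end{thmx}

In particular $H^2(W)\to H^2(Y)$ is injective, so $c_1(W)$ is torsion whenever $c_1(W_0)$ is. Hence \cite[Theorems 1.1 and 1.6]{Z4}, which prove the following for fillings with torsion first Chern class, hold for all fillings.

\begin{corx}
If $W_0^{2n}$ is flexible, $n\ge 3$, and $c_1(W_0)$ is torsion, then every exact filling of $\partial W_0$ has the integral intersection form of $W_0$. If moreover $n\equiv6\bmod 8$, the form is even, and $W_0$ consists of a ball and $n$-handles, then every exact filling is diffeomorphic to $W_0$.
\end{corx}

\subsection{Method}
The grading of the boundary filters the Floer complex of $W$, and the associated graded is the complex of $W_0$. This spectral sequence is due to Zhou \cite{Z4}. We add three ingredients.

First, we apply the filtration to the V-shaped model of Rabinowitz Floer homology \cite{CFO,CO}, where the associated graded is acyclic. This gives $SH^*(W)=0$. A different use of Rabinowitz Floer homology for filling problems appears in \cite{Z5}.

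Second, we use the Euler classes of the Fourier modes of $\det TW$ on the loop space. The viewpoint is Givental's \cite{Gi}, and the resulting operators are a form of the connection on equivariant Floer cohomology studied by Seidel \cite{Se}. They have different eigenvalues on different levels of the filtration. This forces degeneration and recovers the grading of $H^*(W)$.

Third, when $c_1(Y)\ne0$, we construct contact forms for which the unit dies at bounded action, while curves of bounded energy are too small to detect $c_1$. This uses Gromov's construction of isosymplectic embeddings, Lazarev's zigzags, and the $h$-principles of Murphy and Eliashberg--Murphy.

\begin{remark}
We do not know whether the condition on $\pi_1$ in Theorem \ref{A} can be dropped for all ADC manifolds, or whether Theorem \ref{B} holds without a capacity assumption. We also do not prove the conjecture, recalled in \cite{Z1}, that exact fillings of a flexibly fillable manifold are unique. Theorem \ref{C} is its cohomological part.
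\end{remark}

\subsection*{Organization of the paper}
The Floer complexes of two fillings are compared in \S\ref{s2}. Vanishing and the spectral sequence are treated in \S\ref{s3}, and degeneration in \S\ref{s4}. Theorems \ref{A} and \ref{B} are proved in \S\ref{s5}, and Theorem \ref{C} in \S\ref{s6}.

\section{Floer complexes and neck-stretching}\label{s2}
Contact manifolds and fillings are compact and connected. In \S\S\ref{s2}--\ref{s3} the coefficient ring $R$ is $\Z$, $\Q$ or $\mathbb F_p$.

\subsection{Floer cohomology with finite slope}
We use the conventions of \cite[\S2]{Z1} and only contractible loops. The action is $-\int x^*\lambda+\int H$. A solution of $\partial_sv+J(\partial_tv-X_H)=0$ runs from its input at $s=+\infty$ to its output at $s=-\infty$, and the differential increases the action.

We also need the Borel construction \cite{BO2}. For $M\ge0$, let $\theta\in S^1$ act on a loop $x$ and a point $z\in S^{2M+1}$ by $(x(\cdot-\theta),e^{2\pi i\theta}z)$, and take invariant families $H_{t,z}$, $J_{t,z}$. A \emph{trajectory} is a pair $(v,z)$, modulo $S^1$, where $z$ is a negative gradient line of $\sum j|z_j|^2$ and $v$ solves the Floer equation with parameter $z(s)$. We usually omit $z$. A generator over the $j$th critical circle carries a factor $u^j$ of degree $2j$. Restricting to $S^{2m+1}$, $m\le M$, gives a quotient complex, the \emph{truncation} at $m$.

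Write $HF_M(W;\tau)$ for the cohomology at a slope slightly larger than $\tau\in\R$. Then $SH^*(W)=\varinjlim HF_0(W;\tau)$ and $HF_M(W;0)=H^*(W)[u]/u^{M+1}$. We say that \emph{the unit dies at slope $\tau$} if $1$ maps to zero in $HF_0(W;\tau)$ with integer coefficients. By the Viterbo transfer, this property passes to exactly embedded Liouville domains. If the unit dies at slope $1$, then
\begin{equation}\label{eq:zero}
HF_M(W;\tau)\to HF_M(W;\tau+M+1)\quad\text{is zero for all }\tau\in\R .
\end{equation}
For $M=0$ this map is the product with the image of the unit in $HF_0(W;1)$. The general case follows from the filtration by powers of $u$.

\subsection{Controlled pairs}
Let $\Omega$ be the Fubini--Study form on $\CP^n$ representing $c_1(\cO(1))$. Fix $\ell_0>0$ such that loops of total length less than $\ell_0$ bound discs in convex balls, of total area less than $1/10$. These discs give preferred trivializations of $\cO(1)$ along short loops.

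Let $W_0,W$ be exact fillings of $Y$. Once a contact form is chosen, we replace them by the domains that it bounds in their completions.

\begin{definition}
Let $\eta D<\ell_0$. A \emph{$(D,\eta)$-control} for $(W_0,W)$ consists of a contact form $\alpha$, a compatible almost complex structure $J$ on $\widehat W_0$, a map $\kappa:\widehat W_0\to\CP^n$, and an isomorphism $\det T\widehat W_0\cong\kappa^*\cO(1)$, with the following properties.
\begin{enumerate}
\item[(C1)] Near $\{r\ge1\}$, $J$ is cylindrical and $\kappa$ is independent of $r$. Everywhere, $|d\kappa|\le\eta$ in the metric of $J$.
\item[(C2)] Reeb orbits of period at most $D$ are non-degenerate. Those that are contractible in $W_0$ or $W$ are contractible in $Y$, and have positive degree in the preferred trivialization.
\end{enumerate}
The pair is \emph{controlled} if, for every $D$ and every small $\eta$, it has a $(D,\eta)$-control for which the unit of $W_0$ dies at slope $1$.
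\end{definition}

By rescaling, any slope independent of $(D,\eta)$ may replace $1$ here.

\begin{example}\label{ex:ADC}
In Theorems \ref{A} and \ref{B}, a constant $\kappa$ and small perturbations of the forms $\alpha_i$ give controls for all $(D,\eta)$. The domains they bound lie in the one bounded by $\alpha_1$. So in Theorem \ref{A} the pair is controlled.
\end{example}

\subsection{The complexes}
Fix $M$ and $b\ge1$. In this section $K$ denotes constants depending only on $b$ and $n$. Take a control with $D$ large and $\eta$ small in terms of these constants, and move $b$ slightly so that $b$ and $2b$ are not periods. Extend $J$ from the end over $W$. Likewise extend the pulled back Fubini--Study connection to a unitary connection on $L=\det T\widehat W$, and denote its Chern form again by $\Omega$. On $\widehat W_0$ we use the pulled back connection everywhere.

To stretch the neck, multiply the Liouville forms by $\rho\in\{\frac12,\frac13,\dots\}$, so that $\widehat W=W\cup Y\times[\rho,\infty)$, and similarly for $W_0$. The two completions share the end $\{r>\rho\}$. Let $h(r)$ vanish for $r\le2$, be strictly concave on $(2,3)$, have slope $-2b$ on $[3,7]$, be strictly convex on $(7,8)$, and have slope $b$ for $r\ge8$. An orbit in $\{7<r<8\}$ whose \emph{slope} $h'(r)$ lies in $[-b,b]$ is called \emph{outer}. The action $h-rh'$ has derivative $-rh''$. Hence outer orbits have action at most $-b$, their action decreases with the slope, and all other orbits have larger action. All trajectories have energy at most $K$.

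We perturb in two stages. First, perturb the orbits of slope zero by a $C^2$-small Morse function on $Y$, and perturb $(h,J)$ slightly, invariantly and generically near the other outer orbits. We do this in the same way for both fillings. It makes all trajectories between outer generators regular, for every $\rho$. It does the same for \emph{punctured trajectories}, that is, trajectories in $Y\times(0,\infty)$ with finitely many negative punctures asymptotic to Reeb orbits; see \cite{BO1,BO2}. Second, after all other choices, make a much smaller generic perturbation near the remaining orbits. By regularity and compactness, this changes no count of rigid objects between outer generators.

For $|\tau|\le b$, let $C^\tau$ be the subcomplex obtained by omitting the outer generators of slope greater than $\tau$. Its cohomology is $HF_M(W;\tau)$, and the inclusions induce the continuation maps; cf.\ \cite[\S2]{CO}. Put $C^{(\tau',\tau]}=C^\tau/C^{\tau'}$, and $C^{[0,\tau]}=C^{(-\epsilon,\tau]}$ for tiny $\epsilon$. Then $C^{[0,0]}$ is a Morse complex of $Y\times\CP^M$, and $C^0\to C^{[0,0]}$ induces restriction to $Y$. We write
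\[
\delta:H(C^{(0,\tau]})\to H^*(W)[u]/u^{M+1}
\]
for the connecting map.

By (C2), the two fillings have the same outer generators. Give them the degree $|x|=n-\mu_{CZ}+2j$, using the preferred trivializations. A Reeb orbit $\gamma$ produces the indices $\mu_{CZ}(\gamma),\mu_{CZ}(\gamma)+1$ at positive slope, and $-\mu_{CZ}(\gamma),1-\mu_{CZ}(\gamma)$ at negative slope. Therefore
\begin{equation}\label{eq:deg}
|x|\le2n-4+2M,\qquad 0\le|x|\le2n-1+2M,\qquad |x|\ge3
\end{equation}
for positive, zero and negative slope respectively.

Let $c(v)$ be the integer nearest to $\int v^*\Omega$. It is the Chern number of $v$ relative to the preferred trivializations. A trajectory from $y$ to $x$, possibly with punctures at $\gamma_1,\gamma_2,\dots$, has index
\begin{equation}\label{eq:ind}
|x|-|y|+2c(v)-\sum\deg\gamma_j
\end{equation}
before dividing by translation.

\subsection{Comparing the two fillings}
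\begin{lemma}\label{lem:chern}
Let $v$ be a trajectory in $\widehat W_0$, or a punctured trajectory, between outer generators. Then $c(v)=0$, and the punctures have total period at most $K$. Also $c(v)=0$ for Floer planes, and for continuation trajectories between non-constant orbits, in $\widehat W_0$. Here the energy is at most $K$, and the Hamiltonians are small perturbations of radial ones of slope at most $K$ in absolute value, constant for $r\le2$ and linear for $r\ge 8$.
\end{lemma}
\begin{proof}
The map $v$ is holomorphic in $\{r\le2\}$. For a regular value $\sigma<2$, the domain $\Sigma_\sigma=\{r\circ v\le\sigma\}$ has symplectic area $\sigma\int_{\partial\Sigma_\sigma}v^*\alpha$. The integral is non-decreasing in $\sigma$, so it is at most $K$. This bounds the periods. It also shows that $v$ has area at most $K$ in each region $\{\sigma/4\le r\le\sigma\}$, measured in the cylindrical metric, and in $W_0$, measured in the metric of (C1).

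By the coarea formula, there are levels $2>\sigma_1>\sigma_2>\cdots$, one in each dyadic interval and descending to $\rho$ or $0$, such that $v(\partial\Sigma_{\sigma_j})$ has cylindrical length at most $K$. Outside $\Sigma_{\sigma_1}$, the integral of $|dv|^2$ over each strip $[j,j+1]\times S^1$ is at most $K$. So there are $s_j\in[j,j+1]$, $j\in\Z$, such that $v$ has length at most $K$ on $\{s=s_j\}\setminus\Sigma_{\sigma_1}$.

The domains $\Sigma_{\sigma_j}$ and $\Sigma_{\sigma_1}\cup\{s\le s_j\}$ form a nested family running from the empty set to the whole domain. By (C1), the image under $\kappa\circ v$ of the boundary of each, asymptotic orbits included, has length at most $K\eta<\ell_0$. So the integral of $v^*\Omega$ over each is within $1/10$ of an integer. The integral changes by at most $K\eta^2<1/10$ from one domain to the next, and it is continuous at the limits $\sigma_j\to0$ and $s_j\to\pm\infty$. Hence the integer is always $0$.
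\end{proof}

In particular, for $W_0$ the differential on outer generators has degree one. So does $\delta$. Indeed, continuation isomorphisms deform $h$ to a convex function that is constant for $r\le2$. For such a function $\delta$ counts Floer planes followed by Morse trajectories \cite[Proposition 2.10]{Z1}, \cite{Z2}. All these curves have $c(v)=0$.

\begin{lemma}\label{lem:stretch}
For small $\rho$, in either filling, every non-constant trajectory from an outer generator $y$ to an outer generator $x$ has $|x|>|y|$. If $|x|=|y|+1$, it lies in $\{r>\rho\}$.
\end{lemma}
\begin{proof}
There are finitely many generators, so consider such trajectories $v_\nu$ with fixed ends and $\rho_\nu\to0$. Apply SFT compactness \cite{BEHWZ}, as in \cite[\S9.5]{CO}. Every loop $v_\nu(s,\cdot)$ has action at most $-1/2$. In contrast, constant loops in $\{r\le2\}$ have action $0$, and loops of bounded cylindrical length sinking to $r=0$ have action tending to $0$. So no essential circle of the cylinder is pinched in the neck, and breaking occurs only at outer generators.

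The top level of the limit is thus a chain of $p\ge1$ non-constant, possibly punctured, trajectories from $y$ to $x$. Each puncture arises from a contractible circle in the cylinder. Its Reeb orbit $\gamma_j$ is therefore contractible in the filling, and has positive degree by (C2). Each member of the chain has index at least one. By \eqref{eq:ind} and Lemma \ref{lem:chern},
\begin{equation}\label{eq:limit}
|x|-|y|\ge p+\sum\deg\gamma_j .
\end{equation}
This proves the first claim. If $|x|=|y|+1$, there are no punctures, so the $v_\nu$ stay in a compact subset of $Y\times(0,\infty)$.
\end{proof}

The first claim survives the second perturbation, by Floer compactness. We conclude that \emph{the differential of $C^{(\tau',\tau]}(W)$ is that of $C^{(\tau',\tau]}(W_0)$ plus terms raising the degree by $3,5,\dots$.}

\section{Vanishing and the spectral sequence}\label{s3}
Throughout this section $(W_0,W)$ is controlled, and we use controls for which the unit of $W_0$ dies at slope $1$.

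\subsection{Vanishing}
Let $M=0$.

\begin{lemma}\label{lem:iterate}
Let $k\le0\le\tau$, $m=2n-k$ and $b>\tau+2m$. Let $y\in C^\tau(W)$ be a cocycle whose outer terms have degree at least $k$. Then the image of $y$ in $C^{[0,\tau+2m]}(W)$ has a primitive supported in degrees at least $k-1$.
\end{lemma}
\begin{proof}
For $W_0$, the maps $H(C^{(\tau_1,\tau_2]})\to H(C^{(\tau_1+2,\tau_2+2]})$ vanish. Indeed, by \eqref{eq:zero} a class lifts to $H(C^{\tau_2+1})$ after a shift by one, and the lift dies after another.

Project $y$ to $C^{(-b,\tau]}$. Its part of degree $k$ is a cocycle for $W_0$, so it has a primitive $w$ for $W_0$, of degree $k-1$, in $C^{(-b+2,\tau+2]}$. In the complex of $W$, the cocycle $y-dw$ is supported in degrees at least $k+1$. After $m$ such steps the remainder lies in $C^{(-b+2m,\tau+2m]}$ and in degrees at least $2n$. By \eqref{eq:deg}, it projects to zero in $C^{[0,\tau+2m]}$.
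\end{proof}

\begin{corollary}\label{cor:vanish}
For $b>4n$ there is a cocycle $x\in C^{(0,4n]}(W)$, supported in degrees at least $-1$, with $\delta x$ invertible in $H^*(W)$. In particular $SH^*(W)=0$.
\end{corollary}
\begin{proof}
Apply Lemma \ref{lem:iterate} with $k=\tau=0$ to a cocycle representing $1$. Let $x$ be the part of the primitive with positive slope. Then $\delta x$ restricts to $1$ on $Y$, so $\delta x-1$ is nilpotent. The unital ring map $H^*(W)\to SH^*(W)$ kills the invertible element $\delta x$.
\end{proof}

\subsection{Passing to the limit}\label{ss:limit}
The complexes for different controls are not related by filtered maps in an obvious way, so we use an ultraproduct in place of a direct limit. Fix $M$ and a non-principal ultrafilter on $\mathbb N$. For each $i$, choose complexes $C_i$ as above with $b\ge i$. For $m\le M$, let $\bC_m(W)$ consist of the sequences $y_i\in C_i^{(0,\tau]}(W)$, truncated at $m$ and supported in degrees at least $k$, for some $\tau,k$ independent of $i$. Two sequences are identified if they agree for almost all $i$, in the sense of the ultrafilter.

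This is a complex over the ultrapower $\mathbf R$ of $R$, which is a field if $R$ is. Whenever we use $\bC_m$, singular cohomology has coefficients in $\mathbf R$. Nothing is lost. Betti numbers are unchanged, and an $\mathbf R$-linear isomorphism $H^*(W)\cong H^*(W_0)$ over $H^*(Y)$ is given by a sequence of matrices, almost all of which define such an isomorphism over $R$.

Ultraproducts and direct limits are exact. Since \eqref{eq:zero} holds uniformly in $i$, we get a graded isomorphism
\begin{equation}\label{eq:W0}
\delta:H^*(\bC_m(W_0))\xrightarrow{\ \cong\ }H^{*+1}(W_0)[u]/u^{m+1}.
\end{equation}

\begin{proposition}\label{prop:ss}
The map $\delta:H(\bC_0(W))\to H^*(W)$ is an isomorphism. Let $G^k\subset H^*(W)$ be the image of the cocycles supported in degrees at least $k-1$. There is a spectral sequence starting from $E^k=H^k(W_0)$, with differentials raising $k$ by at least $3$, and converging to $E^k_\infty=G^k/G^{k+1}$.

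Restriction maps $G^k$ into $H^{\ge k}(Y)$. It induces a morphism to the degenerate spectral sequence of $H^*(Y)$, given on the initial page by $H^k(W_0)\to H^k(Y)$.
\end{proposition}
\begin{proof}
The cap product with $\beta\in H^*(W)$ counts trajectories with an incidence condition. By Lemma \ref{lem:stretch} it does not lower the degree of outer generators, and it does not raise their slope. With $x$ from Corollary \ref{cor:vanish}, we have $\delta(\beta\cap x)=\pm\beta\cup\delta x$. So $\delta$ is onto.

If $\delta y=0$, then almost every $y_i$ extends to a cocycle of $C_i^\tau$. The added outer terms have non-negative degree by \eqref{eq:deg}. Lemma \ref{lem:iterate} gives primitives of $y_i$ with uniform bounds on slope and degree. So $\delta$ is injective.

The filtration of $\bC_0(W)$ by degree is exhaustive and vanishes above degree $2n-4$, so its spectral sequence converges. The initial page is given by Lemma \ref{lem:stretch} and \eqref{eq:W0}. The last claims follow from Lemma \ref{lem:stretch}, applied to the component $C^{(0,\tau]}\to C^{[0,0]}$ of the differential.
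\end{proof}

\section{Degeneration}\label{s4}
In this section $R=\Q$.

\subsection{Euler classes of Fourier modes}
For a loop $x$, the eigenvalues of $\nabla_t$ on sections of $x^*L$ are simple and form a coset of $2\pi i\Z$. The pairs $(x,a)$, with $a\in\R$ and $-2\pi ia$ an eigenvalue, form an infinite cyclic covering of the loop space. It carries $S^1$-equivariant line bundles
\[
\cE_k|_{(x,a)}=\ker\bigl(\nabla_t+2\pi i(a-k)\bigr),\qquad k\in\Z .
\]
At a generator $x$, the possible values of $a$ are within $1/10$ of the integers. We write $q^ax$ for the lift nearest to $a\in\Z$, and call $a$ its \emph{level}. By Stokes' theorem, the level changes by $-c(v)$ from the input to the output of a trajectory. The Floer complex of the covering is therefore $C[q^{\pm1}]$, with trajectories weighted by $q^{-c(v)}$. It is graded, with $|q|=-2$.

Let $e_k$ be the cap product with the equivariant Euler class of $\cE_k$. It counts parametrized trajectories of index two for which a generic invariant section of $\cE_k$ vanishes at $s=0$. We use the following sections. For a linear form $\ell$ on $\C^{M+1}$, put $t_\ell(z)=\arg\ell(z)/2\pi$. For a section $\sigma$ of $L$, let $S_{\ell,\sigma}(x,a,z)$ be the element of $\cE_k$ whose value at $t_\ell(z)$ is $e^{-1/|\ell(z)|}\sigma(x(t_\ell(z)))$, and zero if $\ell(z)=0$. These sections are invariant, smooth on moduli spaces, and span every fibre. So finite linear combinations suffice for transversality.

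Like any cap product, $e_k$ is a cochain map of degree two. It preserves the subcomplexes $C^\tau[q^{\pm1}]$ and descends to truncations. Up to homotopy it is independent of the section and commutes with continuation maps. On $H(C^0[q^{\pm1}])$ it can therefore be computed with a $C^2$-small autonomous Hamiltonian, for which it is the cup product on the constant loops. At level $a$, the restriction of $\cE_k$ to these loops is $L$, with $S^1$ acting with weight $a-k$. Taking $u$ to be the Euler class of weight one, we get
\begin{equation}\label{eq:euler}
e_k(q^a\beta)=q^a\bigl(c_1(W)+(a-k)u\bigr)\beta,\qquad\beta\in H^*(W)[u]/u^{M+1}.
\end{equation}

In a complex of outer generators, let $F^a$ be the span of the levels at least $a$. By \S\ref{s2}, it is a subcomplex, and $F^a/F^{a+1}$ is the complex of $W_0$ at level $a$.

\begin{lemma}\label{lem:gr}
For small $\rho$ and suitable sections, every $e_k$ preserves $F^a$ and induces on $F^a/F^{a+1}$ the operator $e_k$ of $W_0$.
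\end{lemma}
\begin{proof}
A trajectory of index two from $y$ to $x$ changes the level by the integer $(|x|-|y|-2)/2$, which is non-negative by Lemma \ref{lem:stretch}. It remains to show that, when $|x|-|y|=2$, only trajectories in the common end contribute.

Before choosing $\rho$, consider the countably many punctured trajectories $(v,z)$ of index one, modulo translation. For generic $\ell$, each of them has $\ell(z(s))\ne0$ for all $s\in[-\infty,\infty]$, and the path $s\mapsto(s,t_\ell(z(s)))$ misses the punctures. A generic $r$-independent section $\sigma$ of $L$ on the end has no zero on the images of these paths. Extend $\sigma$ over both fillings.

Suppose that $v_\nu$ has $|x|-|y|=2$ and leaves $\{r>\rho_\nu\}$, with $\rho_\nu\to0$. The limit has a puncture, so by \eqref{eq:limit} its top level is a single punctured trajectory of index one. After translation, the convergence is uniform away from the puncture. Hence $S_{\ell,\sigma}$ vanishes nowhere along $v_\nu$, ends included, for large $\nu$.

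So for small $\rho$, the section $S_{\ell,\sigma}$ has no zero along any trajectory with $|x|-|y|=2$ that leaves $\{r>\rho\}$. These trajectories form a compact set modulo translation, because the broken ones lie in $\{r>\rho\}$ by Lemma \ref{lem:stretch}. The property therefore persists under a small generic perturbation of the section. Choose the perturbation to agree for both fillings on loops in the common end.
\end{proof}

\subsection{Separating the levels}
\begin{proposition}\label{prop:deg}
Let $(W_0,W)$ be controlled, and take $M$ in \S\ref{ss:limit} large in terms of $n$. Then the rational spectral sequence of Proposition \ref{prop:ss} degenerates, and $G^k\subset H^{\ge k}(W)$ for all $k$.
\end{proposition}
\begin{proof}
We work in $\bC_m(W)[q^{\pm1}]$ for various $m\le M$. By \eqref{eq:deg},
\begin{equation}\label{eq:bound}
F^a=0\quad\text{in degree }j\text{ whenever }j+2a>2n-4+2m .
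\end{equation}
By \eqref{eq:W0}, \eqref{eq:euler} and Lemma \ref{lem:gr}, $H(F^a/F^{a+1})$ is $H^*(W_0)[u]/u^{m+1}$, and $e_j$ acts on it by $c_1(W_0)+(a-j)u$. In particular $e_a^n$ acts by zero. So the operator
\[
\Pi_r=e_{r-1}^n\cdots e_1^ne_0^n
\]
annihilates $H(F^0/F^r)$, and maps $H(F^0)$ into the image of $H(F^r)$. On the other hand, in $\Q[c,u]/c^n$,
\begin{equation}\label{eq:divide}
\prod_{j=0}^{r-1}\bigl(c+(a-j)u\bigr)^n\ \text{ divides }\ u^{n(r+1)}\qquad\text{if }a\notin\{0,\dots,r-1\}.
\end{equation}
Indeed, the product is $u^{nr}$ times an invertible polynomial in the nilpotent element $c/u$.

Let $\beta\in H^k(W_0)$, viewed in $H^{k-1}(F^0/F^1)$. Suppose it lifts to $y\in H^{k-1}(F^0/F^r)$ in the truncation at $m$. The obstruction $o\in H^k(F^r/F^{r+1})$ to lifting further satisfies $\Pi_ro=0$, because $\Pi_ry=0$. By \eqref{eq:divide}, $u^{n(r+1)}o=0$. So $o$ vanishes in the truncation at $m-n(r+1)$, and there $y$ lifts to $F^0/F^{r+1}$.

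Now fix $m=n(2n+1)$. If $M$ is large enough, repeating this step lifts $\beta$ to $H^{k-1}(F^0/F^{m+n})$ in the truncation at $m$. By \eqref{eq:bound}, the lift is a class $y\in H^{k-1}(F^0)$.

The class $\Pi_{2n}y$ comes from $F^{2n}$ and has degree at least $4n^2-1$. It vanishes by \eqref{eq:bound}. Write $\delta y=\sum q^a\beta_a$, with $\beta_a\in H^*(W)[u]/u^{m+1}$ of degree $k+2a$. From $\Pi_{2n}\delta y=0$, \eqref{eq:euler} and \eqref{eq:divide}, we get $u^m\beta_a=0$ for $a<0$. That is, $\beta_a$ vanishes modulo $u$ for $a<0$.

Truncate at $0$ and set $q=1$. We obtain a cocycle of $\bC_0(W)$ supported in degrees at least $k-1$, with leading term $\beta$, whose image under $\delta$ lies in $H^{\ge k}(W)$. Since $\beta$ is arbitrary, the spectral sequence degenerates. The images of such cocycles for $\beta\in H^{\ge k}(W_0)$ span $G^k$, which gives the second claim.
\end{proof}

\begin{corollary}\label{cor:Q}
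If $(W_0,W)$ is controlled, then $\dim H^*(W;\Q)=\dim H^*(W_0;\Q)$. If moreover $H^j(W_0,Y;\Q)=0$ for $j<p$, then $H^j(W,Y;\Q)=0$ for $j<p$.
\end{corollary}
\begin{proof}
The first claim is degeneration. The hypothesis of the second says that $H^j(W_0)\to H^j(Y)$ is injective for $j<p$ and onto for $j<p-1$. We show the same for $W$. For $\beta\in H^j(W_0)$, take an element of $G^j$ with leading term $\beta$. Its component of degree $j$ restricts to $\beta|_Y$, which gives surjectivity. An element of $G^k\setminus G^{k+1}$ with $k<p$ has non-zero restriction to $Y$. So the kernel of the restriction lies in $G^p\subset H^{\ge p}(W)$, which gives injectivity.
\end{proof}

\section{Fillings of ADC manifolds}\label{s5}
We use the controls of Example \ref{ex:ADC}, so $\kappa$ is constant.

\begin{proof}[Proof of Theorem \ref{A}]
Corollary \ref{cor:vanish} gives $SH^*(W)=0$. By \eqref{eq:deg} and \eqref{eq:W0}, $H^j(W_0)=0$ for $j\ge2n-2$. By duality, $H^j(W_0,Y)=0$ for $j\le2$. Corollary \ref{cor:Q} shows that $H^2(W;\Q)\to H^2(Y;\Q)$ is injective, so $c_1(W)$ is torsion.

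Every Floer cylinder or plane in $\widehat W$ closes up to a sphere by discs in the end, where $\Omega=0$. Hence $c(v)=0$ for all of them. Therefore the complexes $C^{[0,\tau]}$ of the two fillings coincide over $\Z$, and $\delta$ is graded for $W$ too. Now \eqref{eq:W0} and Proposition \ref{prop:ss} give $H^*(W)\cong H^*(W_0)$ over $H^*(Y)$. In particular $H^2(W)\to H^2(Y)$ is injective over $\Z$, so $c_1(W)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
We work over $\Q$. Shift all gradings by $-2M$ and write $u^{-j}$ for $u^{M-j}$. The hypothesis means that $u^{-3n}$ maps to zero in $HF_M(W_0;\tau)$ for some $M\ge3n$ and some $\tau$. If this holds for $\alpha_1$, it holds with the same $M,\tau$ for every smaller form. So we can work with one control, with $b>\tau$, in the complex $C^{(0,\tau]}(W)[q^{\pm1}]$. Here $F^a=0$ in degree $j$ if $j+2a>2n-4$.

For $W_0$, the bundle $\cE_a$ is equivariantly trivial at level $a$. By Lemma \ref{lem:gr}, $e_a$ acts by zero on $H(F^a/F^{a+1})$. Take $y_0\in H^{-1-6n}(F^0/F^1)$ whose image under the map $\delta$ of $W_0$ is $u^{-3n}$. Given $y_{r-1}\in H(F^0/F^r)$, the obstruction to lifting it is killed by $e_r$. So $e_ry_{r-1}$ has a lift $y_r\in H(F^0/F^{r+1})$. The class $y=y_{2n}$ has degree $-1-2n$, and by the degree bound it lies in $H(F^0)$.

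Let $\beta$ be the component of $\delta y$ at level $0$. Its restriction to $Y$ is determined by the leading term $e_{2n}\cdots e_1y_0$, so $\beta|_Y=(2n)!\,u^{-n}$. The class $e_n\cdots e_1e_0y$ comes from $H^1(F^{n+1})=0$. By \eqref{eq:euler},
\[
c_1(W)\cdot\gamma=0,\qquad\text{where }\gamma=\prod_{k=1}^n\bigl(c_1(W)-ku\bigr)\cdot\beta .
\]
The class $\gamma$ has degree $0$, so its coefficient of $u^0$ lies in $H^0(W)$. Restricting to $Y$ shows that this coefficient is $\pm n!\,(2n)!$. Hence $c_1(W)=0$ in $H^2(W;\Q)$. The claim about $\delta_\partial$ is now \cite[Theorem A]{Z1}, which only requires $c_1(W)$ to be torsion \cite[Remark 2.7]{Z1}.
\end{proof}

\section{Flexibly fillable manifolds}\label{s6}
\begin{proposition}\label{prop:flex}
Let $W_0^{2n}$, $n\ge3$, be a simply connected flexible Weinstein domain. Then $(W_0,W)$ is controlled for every exact filling $W$ of $\partial W_0$.
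\end{proposition}

The unit of $W_0$ dies at some slope \cite{BEE,MS}, and $\partial W_0$ is simply connected. Given $(D,\eta)$, it therefore suffices to find a domain $X'$ that is Weinstein homotopic to $W_0$, embeds symplectically in $W_0$, and satisfies (C1) and (C2). The embedding is exact because $X'$ is simply connected. We construct $X'$ in the next three subsections.

\subsection{A large subcritical part}
Let $\varphi\ge0$ be an exhausting Weinstein Morse function on a simply connected Weinstein manifold $\widehat V^{2n-2}$, with critical values below $1$. Put $V=\{\varphi\le1\}$ and
\[
X_{N,\epsilon}=\{\varphi+|w|^2/\epsilon\le1\}\subset(\widehat V\times\C,\ N\lambda_V+\lambda_\C).
\]
Rescaling $w$ identifies these domains smoothly and turns them into a Weinstein homotopy. By the splitting, existence and uniqueness theorems of \cite[Chapters 13--14]{CE}, we may assume the following for a suitable $V$.
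\begin{enumerate}
\item[(a)] If $n\ge4$, then $W_0$ is $X_{1,1}$ with $n$-handles attached along a loose link $\Lambda$.
\item[(b)] If $n=3$, then $W_0=X_{1,1}\natural F$, with $F$ flexible and simply connected and $c_1(F)=0$.
\end{enumerate}
For (b) it suffices to split $W_0$ smoothly, and we may suppose $c_1(W_0)\neq0$. Take a handle decomposition without $1$-handles. After sliding $2$-handles, the cochain $c_1$ is non-zero on just one of them. The attaching spheres of the $3$-handles have zero intersection number with its belt sphere. The complement of that belt sphere is simply connected, so the Whitney trick removes the intersections. This $2$-handle can then be attached last, along a trivial circle.

The next lemma is Gromov's construction of isosymplectic embeddings \cite[\S12.1]{EMi}.

\begin{lemma}\label{lem:squeeze}
Given $N\ge1$, for small $\epsilon$ there is an isotopy of embeddings $j_t:X_{1,\epsilon}\to W_0$, starting at the inclusion and staying near $V\times0$, with $j_t^*\omega=\omega_t\oplus\omega_\C$. Here $\omega_t$ is a path from $\omega_V$ to $N\omega_V$, as $C^0$-close as we like to the straight path.
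\end{lemma}
\begin{proof}
Near $V$, write $\omega_V=\sum df_l\wedge dg_l$. We pass from $\omega_V$ to $N\omega_V$ by adding small multiples of these terms in cyclic order. So consider a symplectic embedding of $(V,\omega')$ with trivialized normal bundle, and one term $df\wedge dg$. A neighbourhood of the image is the product with a small disc. Choose an area preserving immersion $\iota$ of a large rectangle into this disc, by winding it around a thin annulus. The graphs of $t\,\iota(0,g)$, followed by those of $\iota(tf,g)$, $t\in[0,1]$, form an isotopy of embeddings. The induced forms are first $\omega'$ and then $\omega'+t\,df\wedge dg$. Concatenate these isotopies and apply the symplectic neighbourhood theorem with parameters.
\end{proof}

Put $X=X_{N,\epsilon}$. Since $X\cup\partial X\times[1,2]\cong X_{2N,2\epsilon}$, the lemma embeds this enlarged domain symplectically in $W_0$, for any $N$ and small $\epsilon$. We identify it with its image.

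In case (a), perturb $\Lambda$ smoothly so that its projection to $\widehat V$ is an immersion with finitely many double points. The class $c_1(V)$ vanishes on each component, since the component bounds a core disc. Hence it vanishes on the image of the projection. So there is a map $\widehat V\to\CP^n$ classifying $\det T\widehat V$ that is constant near this image. In case (b), take a classifying map that is constant on a ball in $V$. Let $\kappa$ be the pullback of this map to $X$. It is constant near an open set $O\subset\partial X$, which contains $\Lambda$ in case (a).

From now on $K$ denotes constants independent of $N,\epsilon,D$. Let $Z$ be the Liouville field and $R_\alpha$ the Reeb field of $X$. On $V$ we have $d\varphi(Z_V)+1-\varphi\ge1/K$, and the $V$-component of $R_\alpha$ is $X_\varphi$ divided by $N(d\varphi(Z_V)+1-\varphi)$. Embed $\CP^n$ isometrically in Euclidean space, and let $\kappa_a$ be the components of $\kappa$. Then
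\begin{equation}\label{eq:small}
|\{\kappa_a,\kappa_{a'}\}|\le K/N\ \text{ on }X,\qquad |d\kappa(R_\alpha)|\le K/N,\quad|d\kappa(Z)|\le K\ \text{ on }\partial X .
\end{equation}

A Reeb orbit of period at most $D+1$ projects to a closed orbit of $X_\varphi$ of period at most $K(D+1)/N$. For large $N$ the latter is a critical point $p$ of $\varphi$. The Reeb orbit is then a $k$-fold cover of the circle over $p$. It is non-degenerate, with $\mu_{CZ}=2k+n-1-\operatorname{ind}p\ge2$, so it has positive degree.

\subsection{Attaching the handles}
We recall the Reeb dynamics of thin Weinstein handles. Fix a generic period bound and generic attaching spheres. For sufficiently thin handles, the orbits below the bound are non-degenerate, and consist of the old orbits and the following new ones.
\begin{itemize}
\item For $n$-handles, there is one orbit for each cyclic word $c_1\cdots c_m$ of Reeb chords of total length below the bound. It has degree $\sum|c_j|+n-3$ \cite{BEE,Ek,La}.
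\item For a $1$-handle, the new orbits lie in the handle and have positive degree \cite[proof of Theorem 3.15]{La}.
\end{itemize}
These degrees are computed in a neighbourhood of the handles and the chords, and need a trivialization of the determinant bundle only there. We attach all handles in $O$ and extend $\kappa$ over them as a constant, so \eqref{eq:small} still holds. For large $N$, this neighbourhood is mapped by $\kappa$ into a small ball, and the resulting trivialization is the preferred one.

\emph{Case (b).} By \cite{La}, $\partial F$ is ADC. So $F$ contains a star-shaped domain $F'$ whose Reeb orbits of period at most $D+1$ are non-degenerate of positive degree. Join $X$ to $F'$ by an arc in $W_0$ starting in $O$, and attach a thin $1$-handle along it. This gives $X'\subset W_0$ satisfying (C2).

\emph{Case (a).} The link $\Lambda$ determines a formal Legendrian link in $O$. By \cite[Chapter 7]{CE}, it is formally isotopic to a Legendrian link $\Lambda_0\subset O$. We take $\Lambda_0$ generic, so that its chords of length at most $D+2$ are non-degenerate and have distinct endpoints. Identify a neighbourhood of $\Lambda_0$ in $O$ with
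\[
U=\{|p|<\epsilon_0,\ |z|<4\epsilon_0\}\subset(J^1\Lambda_0,\ dz-p\,dq),
\]
and let $U'\subset U$ be given by $|z|<\epsilon_0$. For $\Lambda_1\subset J^1\Lambda_0$, let $\Lambda_\theta$ be its image under $(q,p,z)\mapsto(q,\theta p,\theta z)$. We need a scale invariant version of Lazarev's zigzag construction \cite{La}.

\begin{lemma}\label{lem:zigzag}
There is a link $\Lambda_1\subset U'$, loose in $U'$ and formally isotopic to $\Lambda_0$, with the following property. For all small $\theta>0$, every chord of $\Lambda_\theta\subset\partial X$ of length at most $D+1$ is non-degenerate of positive degree.
\end{lemma}
\begin{proof}
A Legendrian arc in $J^1\R$ can be stabilized by adding a curl to its Lagrangian projection. This creates one chord, of degree $1$, and changes the Maslov potential by $\pm2$, with either sign available. Let $A_k$ be the zero section with $k$ curls of the same sign.

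In each component of $\Lambda_0$, choose a domain $S^1\times D^{n-2}$ inside a ball. Arrange that it contains the initial points of all chords of length at most $D+2$ starting on that component, and no terminal points. Let $\Sigma$ be its boundary. Over a thin collar $\Sigma\times I$, replace the zero section by $\Sigma\times A_k\subset T^*\Sigma\times J^1I$. Make a second copy of this modification in a disjoint ball away from all endpoints. The result is loose \cite{Mu}. Its chords in $J^1\Lambda_0$ come in families parametrized by $\Sigma$, and after a Morse perturbation they have degree at least $1$. Scale it, with its loose charts, into $U'$. This is $\Lambda_1$.

For small $\theta$, a chord of $\Lambda_\theta$ of length at most $D+1$ that leaves $U$ is close to a chord of $\Lambda_0$. The two links agree near the endpoints, so the chords coincide. The degree has changed by $2k$, for the appropriate sign of the curls, and is positive for large $k$.

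It remains to check the formal class. The Gauss map $\Sigma\times I\to U(n-1)$ of one modification rotates the complex line spanned by the unit normal of $\Sigma$. The normal map $\Sigma\to S^{n-2}\subset S^{2n-3}$ is null-homotopic, so the Gauss map deforms into $U(1)$, and the rotation class is trivial. Smoothly trivial modifications in a ball with trivial rotation class form a cyclic group. It is detected by the Thurston--Bennequin number for even $n$, and has order at most two for odd $n$ \cite[Appendix A]{Mu}. Our modification changes that number by $\pm k\chi(\Sigma)=0$, and we made it twice.
\end{proof}

\begin{lemma}\label{lem:discs}
For small $\theta$, the link $\Lambda_\theta\subset\partial X$ bounds disjoint Lagrangian discs in $W_0\setminus\operatorname{int}X$, cylindrical near the boundary.
\end{lemma}
\begin{proof}
We use the following case of \cite[Theorem 2.2]{EM}. Let $n\ge4$, and let $\mathcal N^{2n}$ be an exact symplectic manifold with a negative Liouville end, whose contact slice need not be compact. Consider a properly embedded open $n$-disc that ends in a cylinder over a loose Legendrian sphere, and is formally Lagrangian relative to this cylinder. Then it is isotopic, with compact support, to a Lagrangian disc.

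Let $\mathcal N$ be the union of $U'\times(0,2]$ and the complement of $X\cup\partial X\times[1,2]$ in $\operatorname{int}W_0$. Extend the rescaling of $w$, followed by the isotopy of Lemma \ref{lem:squeeze}, to an ambient isotopy. On $X_{1,1}$, the pulled back symplectic forms follow our Weinstein homotopy up to a $C^0$-small error. So the ambient isotopy carries the cores of the $n$-handles to formally Lagrangian discs bounded by the formal link $\Lambda$. Append the trace of a formal isotopy to $\Lambda_1$, just above $r=2$, and then the cylinders $\Lambda_1\times(0,2]$. Apply the theorem to one disc at a time, in the complement of the others. We get disjoint Lagrangian discs in $\mathcal N$, equal to the cylinders over $\Lambda_1$ for $r\le r_0$, for some $r_0<1$.

These discs may enter $X$, so we push them out. For $\theta<r_0$, choose a diffeomorphism $\psi:[\theta,2]\to[1,2]$ with $\psi(r)\ge r$ and $\psi'\ge1/4$, equal to $r/\theta$ near $\theta$ and to $r$ near $2$. The symplectic form on $U\times(0,2]$ is $dr\wedge dz+dq\wedge d(rp)$. Hence
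\[
(q,p,z,r)\mapsto\bigl(q,\ rp/\psi(r),\ z/\psi'(r),\ \psi(r)\bigr)
\]
embeds $U'\times[\theta,2]$ symplectically in $U\times[1,2]$. It is the identity near $r=2$, and near $r=\theta$ it takes the cylinder over $\Lambda_1$ to the cylinder over $\Lambda_\theta$. Cut the discs at $r=\theta$ and apply this map.
\end{proof}

Let $X'$ be $X$ with thin handles attached along $\Lambda_\theta$. By Murphy's theorem \cite{Mu}, formally isotopic loose links are Legendrian isotopic, so $X'$ is Weinstein homotopic to $W_0$. By Lemma \ref{lem:discs} and the Lagrangian neighbourhood theorem, $X'$ embeds in $W_0$. By Lemma \ref{lem:zigzag}, it satisfies (C2).

\subsection{The almost complex structure}
\begin{proof}[Proof of Proposition \ref{prop:flex}]
It remains to arrange (C1) on $X'$. In a collar of the boundary,
\[
\{f,g\}=r^{-1}\{f,g\}_\xi\pm(\partial_rf\cdot R_\alpha g-\partial_rg\cdot R_\alpha f),
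\]
where $\{f,g\}_\xi$ is the pairing of $df|_\xi$ and $dg|_\xi$ given by $d\alpha$. By \eqref{eq:small}, in a thin collar each term is at most $K/N$ for the components of $\kappa$. There, replace $\kappa(y,r)$ by $\kappa(y,\chi(r))$, where $0\le\chi'\le2$, $\chi(r)=r$ at the inner end, and $\chi=1$ near $r=1$. The bounds \eqref{eq:small} persist, and $\kappa$ is now independent of $r$ near the boundary.

For a metric $g$ on a symplectic vector bundle, polar decomposition gives a compatible $J_g$ with $g\le\lambda(g)\,\omega(\cdot,J_g\cdot)$. Here $\lambda(g)$ is the spectral radius of $\omega^{-1}g$, which is monotone in $g$. Let $Q=\sum d\kappa_a^2$. The non-zero eigenvalues of $\omega^{-1}Q$ are those of the matrix of Poisson brackets. So if $g_0$ is $Q$ plus a sufficiently small metric, then $\lambda(g_0)\le K/N$.

The same argument on $\xi$, together with the bound on $d\kappa(R_\alpha)$, gives a cylindrical almost complex structure whose metric $g_c$ satisfies $Q\le\frac KNg_c$ near the boundary. Within that region, interpolate linearly from $\frac KNg_c$ near the boundary to $g_0$. The resulting metric satisfies $g\ge Q$ and $\lambda(g)\le K/N$, for a larger $K$. Thus $J_g$ is cylindrical near the boundary, and $|d\kappa|^2\le K/N$ in its metric. For large $N$, this is (C1).
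\end{proof}

\subsection{Cohomology of fillings}
\begin{proof}[Proof of Theorem \ref{C}]
\emph{Step 1: $SH^*(W)=0$ and $H^{>n}(W)=0$.} By surgery below the middle dimension, attach handles of index at most $n$ to $W_0$, extending the almost complex structure, until the classifying map to $BU$ is $n$-connected. By \cite[Chapter 13]{CE}, they form a flexible Weinstein cobordism $B$. The flexible domain $W_0\cup B$ is simply connected. Its homology is that of $BU$ below degree $n$ and is free in degree $n$, so it is torsion free.

By Proposition \ref{prop:flex}, the pair $(W_0\cup B,W\cup B)$ is controlled. Corollary \ref{cor:vanish} and the Viterbo transfer give $SH^*(W)=0$. For every prime $p$, Proposition \ref{prop:ss} and Corollary \ref{cor:Q} give
\[
\dim H^*(W\cup B;\mathbb F_p)\le\dim H^*(W_0\cup B;\mathbb F_p)=\dim H^*(W_0\cup B;\Q)=\dim H^*(W\cup B;\Q).
\]
So $H^*(W\cup B)$ is torsion free. By Corollary \ref{cor:Q} and duality, it vanishes rationally above degree $n$, and hence integrally. The handles of $B$ have index at most $n$, so $H^{>n}(W)=0$. By duality, $H^k(W)\to H^k(Y)$ is injective for $k<n$ and bijective for $k\le n-2$. The same holds for $W_0$.

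\emph{Step 2: $W_0$ simply connected.} Use the spectral sequence of Proposition \ref{prop:ss} for $(W_0,W)$, with $R=\Z$. For $k<n$, the term $E^k$ injects into $H^k(Y)$. So no differential hits it, and $E^k_\infty\subset E^k$.

It follows that, for $k\le n$, a class lies in $G^k$ exactly when its restriction lies in $H^{\ge k}(Y)$. By Step 1 this means $G^k=H^{\ge k}(W)$, and also $G^{n+1}=0=H^{>n}(W)$. So $E^k_\infty=H^k(W)$ for all $k$, compatibly with restriction. For $k\le n-2$, this group surjects onto $H^k(Y)$, which forces $E^k_\infty=E^k$. A differential could only start from such a $k$, so all differentials vanish. Hence $H^*(W)\cong H^*(W_0)$ over $H^*(Y)$.

\emph{Step 3: the general case.} Now let $B$ be a cobordism from $Y$ to $Y'$ consisting of Weinstein $2$-handles that kill $\pi_1(Y)=\pi_1(W_0)$. Step 2 gives $H^*(W\cup B)\cong H^*(W_0\cup B)$ over $H^*(Y')$. The map $H^k(B)\to H^k(Y')$ is injective for $k\le2n-3$, and $n\le 2n-3$. So the isomorphism commutes with restriction to $B$, and hence to $Y$.

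For $k\ge3$, attaching $B$ does not change $H^k$. For $k=2$, the group $H^2(W)\subset H^2(Y)$ is the image of $H^2(W\cup B)$, and likewise for $W_0$, so the two subgroups agree. For $k\le1$, both groups equal $H^k(Y)$ by Step 1.
\end{proof}

\end{document}
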